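\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bT}{\mathbf{T}}

\title{On a bipartite hypergraph Ramsey problem of Erd\H{o}s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An old problem of Erd\H{o}s asks for the growth rate of the Ramsey number of $B_n$, the $3$-uniform hypergraph formed by all triples that meet both of two disjoint $n$-element sets. As for cliques, the known lower bound is exponential in $n^2$ and the known upper bound is double exponential in $n$. We determine the tower height by showing that $r(B_n)\le 2^{n^{O(1)}}$. Equivalently, every two-coloring of the triples of an $N$-element set contains two disjoint sets of order $(\log N)^{\Omega(1)}$ such that all triples meeting both sets have the same color. It follows that every $2$-colorable $3$-uniform hypergraph has at most single exponential Ramsey number, a statement which fails for four colors.
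\end{abstract}

\section{Introduction}

The \emph{Ramsey number} $r(H;q)$ of a $k$-uniform hypergraph (or $k$-graph) $H$ is the least $N$ for which every $q$-coloring of the edges of the complete $k$-graph $K_N^{(k)}$ contains a monochromatic copy of $H$. We write $r(H)$ for $r(H;2)$. For graphs, the results of Erd\H{o}s and Szekeres~\cite{ESz} and Erd\H{o}s~\cite{E47} show that $r(K_n)=2^{\Theta(n)}$. For $3$-graphs, the classical bounds of Erd\H{o}s, Hajnal and Rado~\cite{EHR, ER} are
\[
2^{\Omega(n^2)}\le r(K_n^{(3)})\le 2^{2^{O(n)}},
\]
and they differ by a whole exponential. With four colors, the stepping-up construction of Erd\H{o}s and Hajnal (see~\cite{GRS}) shows that the double exponential is the truth.

One way to locate the difficulty is to ask which parts of a clique can be found at single exponential cost. A theorem of Erd\H{o}s~\cite{E64} from 1964 gives a monochromatic complete tripartite $3$-graph with parts of order $\Omega(\sqrt{\log N})$ in every two-coloring of $K_N^{(3)}$. Conlon, Fox and Sudakov~\cite{CFS} extended this to any fixed number of parts, where only triples with their vertices in three different parts are considered. Erd\H{o}s also showed that there are disjoint sets $U$ and $W$ of order $\Omega(\sqrt{\log N})$ such that all triples with two vertices in $U$ and one in $W$ have the same color. He asked~\cite{E90} (see also~\cite{CG}) whether the same can be achieved for \emph{all} triples that meet both $U$ and $W$.

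This is a question about the Ramsey number of the \emph{complete bipartite $3$-graph} $B_n$, which has two disjoint parts of order $n$ and whose edges are the triples meeting both parts. The problem of estimating $r(B_n)$ was restated in the survey of Mubayi and Suk~\cite{MS}. To our knowledge, the only bounds in the literature are
\[
2^{\Omega(n^2)}\le r(B_n)\le 2^{2^{O(n)}},
\]
which come from a random coloring and from the inclusion $B_n\subseteq K_{2n}^{(3)}$. Our main result is that the lower bound has the correct tower height.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that $r(B_n)\le 2^{n^C}$ for all $n\ge 2$.
\end{thm}

Thus, Erd\H{o}s's question has a positive answer with $(\log N)^{c}$ in place of $\sqrt{\log N}$, where previously only sets of order $\log\log N$ were guaranteed. Our constant $C$ is very large and we do not obtain the value $C=2$ that the original question asks for.

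Every $2$-colorable $3$-graph $H$ on $n$ vertices is a subgraph of $B_n$, so Theorem~\ref{thm:main} gives $r(H)\le 2^{n^C}$ for all such $H$. Unlike the results on multipartite $3$-graphs quoted above, the theorem is sensitive to the number of colors. Indeed, as we recall in Section~\ref{sec:conclusion}, stepping up gives $r(B_n;4)\ge 2^{2^{\Omega(n)}}$.

The proof distinguishes two cases, according to whether the links of the coloring contain many copies of a complete multipartite graph in one color whose parts are cliques in the other color. If they do not, a short greedy argument finds a monochromatic clique of order $2n$. If they do, we grow several partial copies of $B_n$ by repeatedly duplicating vertices. Each duplication is an application of convexity and may square the density of the configuration at hand, so a direct analysis loses a second exponential. We avoid this by measuring a configuration not by its density, but by a \emph{cost} in which constraints on triples, on pairs and on single vertices have very different weights. The operations we need then have only a polynomial additive error. The proof of this fact rests on a counting lemma for sparse graphs in the style of Kelley and Meka~\cite{KM}, with polynomial dependence on the order of the graph being counted.

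We prove the counting lemma and two of its consequences in Section~\ref{sec:counting} and study the cost in Section~\ref{sec:cost}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:conclusion} contains some remarks and open problems. All logarithms are to base $2$ and $\log^+x=\max(0,\log x)$.

\section{Counting in spread graphs}\label{sec:counting}

A \emph{box} is a product $\prod_{i\in I}X_i$ of nonempty finite sets and a \emph{rectangle} is a box with two factors. We write $\EE$ for the uniform average over a box and identify a probability distribution $P$ on a box with its density, so that $\EE P=1$. A \emph{graph system} on a box consists of a set $G_{ij}\subseteq X_i\times X_j$ for each pair of distinct $i,j\in I$, where $G_{ji}$ is the transpose of $G_{ij}$. A \emph{clique} is a tuple $(x_i)_{i\in I}$ with $(x_i,x_j)\in G_{ij}$ for all $i\ne j$.

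\begin{definition}
A function $f:X\times Y\to[0,\infty)$ is \emph{$(\lambda,K)$-spread} if
\[
\EE f(x,y)u(x)v(y)\le \lambda\,\EE u\,\EE v+2^{-K}
\]
for all $u:X\to[0,1]$ and $v:Y\to[0,1]$. A subset of $X\times Y$ is $(\lambda,K)$-spread if its indicator function is.
\end{definition}

It suffices to check this for indicator functions $u$ and $v$. The restriction of a $(\lambda,K)$-spread function to a rectangle of relative size at least $2^{-k}$ is $(\lambda,K-k)$-spread. Moreover, if $0<\xi\le1$, $K\ge2$ and $P$ is a distribution on $X\times Y$ such that
\begin{equation}\label{eq:criterion}
P(R)\le e^{\xi}\beta^{1-\xi/(2K)}\quad\text{for every rectangle $R$ of relative size $\beta$,}
\end{equation}
then $P$ is $(e^{3\xi},K)$-spread. Indeed, the right-hand side is at most $e^{3\xi}\beta$ when $\beta\ge2^{-4K}$ and at most $2^{-K}$ otherwise.

\subsection{The counting lemma}

Throughout this subsection, $F$ is a graph, we average over a box indexed by $V(F)$ and, for each edge $e=ij$ of $F$, $f_e$ is a function of $(x_i,x_j)$. The upper bound is easy and is essentially the sifting argument of Kelley, Lovett and Meka~\cite{KLM}.

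\begin{lemma}\label{lem:upper}
Suppose that $F$ has $m$ edges, $D\ge0$ and each $f_e$ is $(\lambda_e,K)$-spread, where $f_e\le2^D$ and $\lambda_e\le 2^D$. Let $h$ be a product of $[0,1]$-valued functions, none of which depends on both ends of an edge of $F$. Then
\[
\EE\, h\prod_e f_e\le \Big(\prod_e\lambda_e\Big)\EE h+m2^{mD-K}.
\]
\end{lemma}

\begin{proof}
Let $e=ij$ and fix all variables except $x_i$ and $x_j$. The product of the factors other than $f_e$ has the form $2^{(m-1)D}u(x_i)v(x_j)$ with $u$ and $v$ taking values in $[0,1]$. We may therefore replace $f_e$ by the constant $\lambda_e$, at the price of an additive error of $2^{mD-K}$. Now repeat this for each edge.
\end{proof}

Filmus, Hatami, Hosseini and Kelman~\cite{FHHK} proved a matching lower bound for fixed $F$, under an additional degree condition. We need the error to be polynomial in the order of $F$ and linear in the spreadness parameter. We obtain this by applying the positivity argument of~\cite{KLM, KM} along a repeated bisection of each neighborhood.

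\begin{lemma}\label{lem:lower}
Let $F$ have $M\ge2$ vertices, let $D\ge1$ and $0<\eps\le M^{-20}$ and set $T=MD/\eps$. Suppose that each $f_e$ is $(1+\eps,T^5)$-spread with $\EE f_e=1$ and $f_e\le2^D$. Then
\begin{equation}\label{eq:lower}
\EE\prod_ef_e\ge1-M^{16}\eps.
\end{equation}
Moreover, if $w_e$ are $[0,1]$-valued functions of the same variables with $f_e\le2^D\sqrt{w_e}$, then
\begin{equation}\label{eq:entropy}
-\log\EE\prod_ew_e\le(1+M^{18}\eps)\sum_e\EE f_e\log\frac{f_e}{w_e}+M^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix a vertex $v$ of $F$. For a set $U$ of neighbors of $v$ and a tuple $x_U=(x_i)_{i\in U}$, define
\[
g_U(x_U,y)=\prod_{i\in U}f_{iv}(x_i,y),\qquad Z_U=\EE_y\,g_U(x_U,y),\qquad \gamma_U=\max(\eps',1-Z_U),
\]
where $\eps'=8M\eps$. Let $p$ be an even integer with $T\le p\le2T$.

\begin{claim}\label{claim:merge}
If $U$ and $U'$ are disjoint, then $\gamma_{U\cup U'}\le16\max(\gamma_U,\gamma_{U'})$ with probability at least $1-3\cdot2^{-p}/\eps$.
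\end{claim}

To prove the claim, let $x_U'$ be an independent copy of $x_U$ and let $W=\EE_y\,g_U(x_U,y)g_U(x_U',y)$. For $k=\lceil T^3\rceil$, Lemma~\ref{lem:upper}, applied to $K_{2|U|,k}$, gives $\EE W^k\le2(1+\eps)^{2Mk}\le 2e^{k\eps'/4}$. By Markov's inequality,
\begin{equation}\label{eq:tail}
\Pr(W>1+\eps')\le2e^{-k\eps'/4}.
\end{equation}
Fix $\gamma\in[\eps',2]$. Let $u(x_U)$ be the function $g_U(x_U,\cdot)-1$ if $\gamma_U\le\gamma$ and the zero function otherwise, and define $u'(x_{U'})$ in the same way. Consider $\Gamma=\langle u(x_U),u(x_U')\rangle$, where the inner product is an average over $y$. We have $|\Gamma|\le2^{2MD}$ and, whenever $W\le1+\eps'$, also $\Gamma\le\eps'+2\gamma\le3\gamma$. Every moment $\EE\Gamma^j=\|\EE u^{\otimes j}\|^2$ is nonnegative, while $t^p(1+t/(3\gamma))\le2(3\gamma)^p$ for all real $t\le3\gamma$. Hence, by \eqref{eq:tail} and the choice of $k$,
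\[
\|\EE u^{\otimes p}\|^2=\EE\Gamma^p\le\EE\,\Gamma^p\Big(1+\frac{\Gamma}{3\gamma}\Big)\le2(3\gamma)^p+\frac{4e^{-k\eps'/4}\,2^{2MD(p+1)}}{3\gamma}\le3(3\gamma)^p.
\]
The same holds for $u'$. Since $x_U$ and $x_{U'}$ are independent, the Cauchy--Schwarz inequality gives $\EE\langle u,u'\rangle^p=\langle\EE u^{\otimes p},\EE u'^{\otimes p}\rangle\le3(3\gamma)^p$. Thus, $|\langle u,u'\rangle|\le6\gamma$ with probability at least $1-3\cdot2^{-p}$. If this happens and $\gamma_U,\gamma_{U'}\le\gamma$, then
\[
Z_{U\cup U'}=\langle u,u'\rangle+Z_U+Z_{U'}-1\ge1-8\gamma.
\]
A union bound over the at most $1/\eps$ values $\gamma=2^j\eps'\le2$, $j\ge0$, proves the claim.

We now bisect the neighborhood $N(v)$ repeatedly until we reach singletons and apply Claim~\ref{claim:merge} to each bisection. Outside an event of probability at most $3M2^{-p}/\eps\le\eps2^{-M^2D}$, we obtain
\[
1-Z_{N(v)}\le16^{\lceil\log M\rceil}\max_{i\in N(v)}\gamma_{\{i\}}\le16M^4\sum_{i\in N(v)}\gamma_{\{i\}}.
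\]
Since $\EE Z_{\{i\}}=1$, spreadness gives $\EE(1-Z_{\{i\}})_+=\EE(Z_{\{i\}}-1)_+\le2\eps$, so $\EE\gamma_{\{i\}}\le9M\eps$. Lemma~\ref{lem:upper} then shows that $\EE\,\gamma_{\{i\}}\prod_{e\not\ni v}f_e\le20M\eps$. Therefore,
\[
\EE\prod_ef_e=\EE\, Z_{N(v)}\prod_{e\not\ni v}f_e\ge\EE\prod_{e\not\ni v}f_e-321M^6\eps.
\]
Removing the vertices one at a time, with the same values of the parameters, yields \eqref{eq:lower}.

For \eqref{eq:entropy}, let $t=\EE\prod_ef_e\ge15/16$ and let $P$ be the distribution $t^{-1}\prod_ef_e$. Set $h_e=\log^+f_e+\log(1/w_e)$ where $f_e>0$ and $h_e=0$ elsewhere. Then $0\le f_eh_e\le2^{3D}$ and $\EE f_eh_e\le\EE f_e\log(f_e/w_e)+1$. Applying Lemma~\ref{lem:upper} to $F-e$ and using \eqref{eq:lower}, we get
\[
\EE_Ph_e\le t^{-1}\big((1+\eps)^{M^2}\EE f_eh_e+\tfrac12\big)\le(1+M^{18}\eps)\,\EE f_e\log\frac{f_e}{w_e}+2.
\]
Finally, Jensen's inequality gives $\log\EE\prod_ew_e\ge\EE_P\log(P^{-1}\prod_ew_e)\ge\log t-\sum_e\EE_Ph_e$.
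\end{proof}

\subsection{Blowing up a graph system}

Given a graph system on $\prod_{i\in I}X_i$ and a map $\pi:I\to I$, its \emph{$\pi$-blowup} is the system on $\prod_{i\in I}X_{\pi(i)}$ whose graph between $i$ and $j$ is $G_{\pi(i)\pi(j)}$ if $\pi(i)\ne\pi(j)$ and is complete otherwise. We fix an order on $I$, so that sums over $i<j$ run over unordered pairs.

\begin{lemma}\label{lem:graphblowup}
Let $|I|=M\ge2$, $D\ge1$ and $0<\theta\le(MD)^{-200}$. Suppose that the cliques of a graph system have density $\rho\ge2^{-D}$ and have density at most $\rho\beta^{-\theta}$ in every sub-box of relative size $\beta$. Then there are integers $0\le c_{ij}=c_{ji}\le D+1$, with $c_{ii}=0$, such that:
\begin{enumerate}
\item $\sum_{i<j}c_{ij}\le\log(1/\rho)+M^2$;
\item each $G_{ij}$ has density at least $2^{-c_{ij}}$;
\item for every $\pi:I\to I$, the cliques of the $\pi$-blowup have density at least $2^{-\sum_{i<j}c_{\pi(i)\pi(j)}-2M^2}$.
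\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the uniform distribution on cliques, let $f_{ij}\le2^D$ be its marginal on $X_i\times X_j$ and set $c_{ij}=\lceil\EE f_{ij}\log f_{ij}\rceil$ for $i\ne j$. Let $\eps=1/(M^{20}D)$. Every rectangle of relative size $\beta$ has probability at most $\beta^{1-\theta}$, so \eqref{eq:criterion} with $\xi=\eps/4$ shows that $f_{ij}$ is $(1+\eps,(MD/\eps)^5)$-spread. By Jensen's inequality and Lemma~\ref{lem:upper},
\[
\sum_{i<j}\EE f_{ij}\log f_{ij}=\EE_P\log\prod_{i<j}f_{ij}\le\log\Big(\rho^{-1}\,\EE\prod_{i<j}f_{ij}\Big)\le\log(2/\rho),
\]
which gives the first property. The second is Jensen's inequality again, since $f_{ij}$ is supported on $G_{ij}$. The third is \eqref{eq:entropy} for the functions $f_{\pi(i)\pi(j)}$ with $\pi(i)\ne\pi(j)$, where $w_{ij}$ is the indicator of $G_{\pi(i)\pi(j)}$.
\end{proof}

\subsection{Making a graph system spread}

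The next lemma replaces an arbitrary graph system by a spread one, while nearly preserving the relative density of a prescribed set of cliques. Decompositions of a single graph into spread pieces were studied by Abboud, Fischer, Kelley, Lovett and Meka~\cite{AFKLM}. What matters for us is that the error in \eqref{eq:tighten} is only logarithmic in $D$ and does not depend on $K$.

\begin{lemma}\label{lem:tighten}
There is an absolute constant $C_1$ such that the following holds. Let $M,D\ge2$, $0<\eta\le1$, $T=MD/\eta$ and $K\ge T^{C_1}$. Consider a graph system on a box with $M$ factors whose cliques have density $2^{-b}$, and a set $\cH$ of cliques with density $2^{-a}\ge2^{-D}$. Then there is a sub-box of relative size at least $2^{-K^2}$ and there are $(\lambda_e,K)$-spread subgraphs $G_e'\subseteq G_e$ on this sub-box, with $0<\lambda_e\le1$, such that the members of $\cH$ which are cliques of $(G_e')$ have density $2^{-a'}$ in the sub-box, where $a'\le T^{C_1}$ and
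\begin{equation}\label{eq:tighten}
(1+\eta)a'-\sum_e\log(1/\lambda_e)\le(1+\eta)a-b+C_1M^{20}\log T.
\end{equation}
\end{lemma}

\begin{proof}
Set $\xi=\eta/(4M^{20}D)$, $\theta=\xi/(2K)$ and $\alpha=(1+\eta\xi)/(1+\eta)\in[\frac12,1]$. Given a sub-box of relative size $\beta$ and $[0,1]$-valued weights $w_e$ supported on $G_e$, write $w=\prod_ew_e$ and define
\[
A=\EE 1_{\cH}w^{\alpha},\qquad Z=\EE w,\qquad\Psi=A^{1+\eta}\beta^{\eta\theta}/Z,
\]
where the averages are over the sub-box. Since $A\le Z^\alpha$, we have $\Psi\le Z^{\eta\xi}\beta^{\eta\theta}$. In particular, $\Psi$ extends continuously to $Z=0$ and so attains its maximum. Fix a maximizer. Comparing it with the original system gives $\Psi\ge2^{b-(1+\eta)a}\ge2^{-2D}$. Therefore, $\beta\ge2^{-2D/(\eta\theta)}\ge2^{-K^2}$, $Z\ge2^{-2D/(\eta\xi)}$ and $A\ge\Psi Z\ge2^{-D'}$, where $D'=4D/(\eta\xi)=T^{O(1)}$. We work in this sub-box from now on. Let $P=1_\cH w^\alpha/A$ and $Q=w/Z$, and let $f_e\le2^{D'}\sqrt{w_e}$ be the marginal of $P$ on the pair $e$.

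\medskip
\noindent{\bf 1. The marginals are spread.} Let $R$ be a rectangle in the coordinates of $e$ with relative size $\beta_R$ and $P(R)>0$. Multiplying $w_e$ by $1-t$ on $R$ cannot increase $\Psi$, so differentiating at $t=0$ gives $Q(R)\le(1+\eta\xi)P(R)$. Restricting the box to $R$ cannot increase $\Psi$ either, so
\[
\big(P(R)/\beta_R\big)^{1+\eta}\beta_R^{\eta\theta}\le Q(R)/\beta_R\le e^{\eta\xi}P(R)/\beta_R.
\]
Hence, $P(R)\le e^\xi\beta_R^{1-\theta}$ and, by \eqref{eq:criterion}, $f_e$ is $(1+4\xi,K)$-spread.

\medskip
\noindent{\bf 2. The weights are not too small.} Let $E=\EE_P\log P$ and $\Lambda=\EE_P\log(1/w)$, and let $E_e=\EE f_e\log f_e$, so that $0\le E_e\le E$. Since $E=\log(1/A)-\alpha\Lambda$, we have $\Lambda\le2D'$ and
\begin{equation}\label{eq:psi}
(1+\eta)E+(1+\eta\xi)\Lambda+\log Z=\log(Z/A^{1+\eta})\le(1+\eta)a-b\le2D.
\end{equation}
As $E+\Lambda+\log Z=\EE_P\log(P/Q)\ge0$, this implies that $E\le2D/\eta$.

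To improve the bound on $\Lambda$, assign to each tuple with $w>0$ the vector $\ell$ with entries $\ell_e=\lfloor(M^2/\eta)\log(1/w_e)\rfloor$. On the tuples with a given $\ell$, we have $2^{-\eta}w_\ell\le w\le w_\ell$ for a constant $w_\ell$. Suppose that $P(\ell)>0$ and replace each $w_e$ by the indicator of the corresponding level set. The new value of $A$ is at least $P(\ell)A/w_\ell^\alpha$ and the new value of $Z$ is at most $2^\eta Q(\ell)Z/w_\ell$. By maximality,
\[
P(\ell)^{1+\eta}w_\ell^{-\eta\xi}\le2^\eta Q(\ell).
\]
Take logarithms and average with respect to $P$. Since $\EE_P\log(P(\ell)/Q(\ell))\ge0$, we obtain $\xi\Lambda\le2+\mathrm{H}(\ell)$, where $\mathrm{H}$ is the Shannon entropy under $P$. A nonnegative integer random variable with mean $\mu$ has entropy at most $\log(e(\mu+1))$, and $\EE_P\ell_e\le2M^2D'/\eta$. Thus, $\xi\Lambda=O(M^2\log T)$.

\medskip
\noindent{\bf 3. Passing to level sets.} By the first step, we may apply \eqref{eq:entropy} with $\eps=4\xi$ and with $D'$ in place of $D$. Using the bounds on $E$ and $\xi\Lambda$ from the second step, we get
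\[
-\log Z\le(1+4M^{18}\xi)\Big(\sum_eE_e+\Lambda\Big)+M^2\le\sum_eE_e+\Lambda+O(M^{20}\log T).
\]
Together with \eqref{eq:psi}, this gives
\begin{equation}\label{eq:average}
(1+\eta)E-\sum_eE_e\le(1+\eta)a-b+O(M^{20}\log T).
\end{equation}
Now assign to each tuple the vector $m$ with entries $m_e=\lfloor\log^+f_e\rfloor\le D'$. For a given $m$, let $G_e'$ be the part of $G_e$ on which $\lfloor\log^+f_e\rfloor=m_e$. This graph is $(\lambda_e,K)$-spread with $\lambda_e=\min(1,2^{1-m_e})$. Let $a_m'$ be the resulting value of $a'$. If $m$ is chosen according to $P$, then $\EE_P\log(1/\lambda_e)\ge E_e-2$. Moreover, Jensen's inequality gives $E\ge\EE_P\log(P(m)2^{a_m'})$, so $\EE_Pa_m'\le E+M^2\log(D'+1)$. By \eqref{eq:average}, some $m$ satisfies \eqref{eq:tighten}. Since $\log(1/\lambda_e)\le D'$, this $m$ also has $a'_m=T^{O(1)}$.
\end{proof}

\section{The cost of a pattern}\label{sec:cost}

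In this section and the next, $n$ is sufficiently large, $I=[n]^3$, $M=n^3$ and $\Delta=n^{61}$. We use parameters
\[
L_1=n^{80},\qquad L_2,\qquad K_1,\qquad K_2,\qquad L_3,\qquad\log N,
\]
each of which, after the first, is the $C_0$-th power of the one before it. Here $C_0$ is a sufficiently large absolute integer constant, on which implied constants may depend. In particular, $\log N=n^{O(1)}$. We set $\eta_k=1/L_k$ and $\eta=\eta_1+\eta_2$.

Fix a red/blue coloring $\chi$ of the triples of an $N$-element set $V$ and extend it arbitrarily to a symmetric function on $V^3$. We will use Ramsey's theorem for graphs in the following form. Suppose that the pairs of a finite set, including loops, are colored with $r\ge2$ colors, and let $z_1,\dots,z_k$ be independent uniformly random elements. Since $r(K_k;r)\le r^{rk}$, averaging over the subsequences of a sample of length $r^{rk}$ shows that
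\begin{equation}\label{eq:ramsey}
\Pr(\text{all pairs $z_iz_j$ with $i\ne j$ have the same color})\ge r^{-rk^2}.
\end{equation}

\subsection{Patterns and frames}

\begin{definition}
A \emph{pattern} $\cP$ consists of sets $H_{ij}\subseteq V^3$ for distinct $i,j\in I$, where $(x,y,y')\in H_{ij}$ if and only if $(x,y',y)\in H_{ji}$. A \emph{copy} of $\cP$ is a tuple $(x,\by)\in V\times V^I$ with $(x,y_i,y_j)\in H_{ij}$ for all $i\ne j$. We call $x$ its \emph{apex}. The entries of a copy need not be distinct.
\end{definition}

\begin{definition}
A \emph{frame} is a graph system on a box $X\times\prod_{i\in I}Y_i\subseteq V\times V^I$, whose graphs we denote by $S_i\subseteq X\times Y_i$ and $G_{ij}\subseteq Y_i\times Y_j$. A copy of $\cP$ is \emph{framed} if it is a clique of the frame. Suppose that the box has relative size $2^{-v}$ in $V\times V^I$ and that, within the box,
\begin{itemize}
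\item the tuples with $(x,y_i)\in S_i$ for all $i$ have density $2^{-s}$,
\item the cliques have density $2^{-b}$,
\item the framed copies have density $2^{-a}>0$.
\end{itemize}
The \emph{cost} of the frame for $\cP$ is
\[
(a-b)+\eta_1(a-s)+\eta_2a+\eta_3v=(1+\eta)a-b-\eta_1s+\eta_3v.
\]
The \emph{cost} $J(\cP)$ of $\cP$ is the minimum cost of a frame, or $\infty$ if $\cP$ has no copies.
\end{definition}

All four terms on the left are nonnegative. In particular, a pattern with cost at most $L_1$ has at least $2^{-a-v}N^{M+1}\ge N^{M+0.9}$ copies. Note also that $J(\cP')\le J(\cP)$ whenever every copy of $\cP$ is a copy of $\cP'$. Our first lemma shows that we lose little by insisting that the graphs of the frame be spread.

\begin{lemma}\label{lem:frame}
If $J(\cP)\le L_1$, then there is a frame and there are numbers $s_i,g_{ij}\ge0$ such that $S_i$ is $(2^{-s_i},K_2)$-spread, $G_{ij}$ is $(2^{-g_{ij}},K_2)$-spread and, with $s^*=\sum_is_i$ and $g^*=\sum_{i<j}g_{ij}$,
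\begin{equation}\label{eq:frame}
(a-s^*-g^*)+\eta_1(a-s^*)+\eta_2a+\eta_3v\le J(\cP)+\Delta/2.
\end{equation}
Moreover,
\begin{equation}\label{eq:apriori}
-1\le a-s^*-g^*\le3L_1,\qquad a-s^*\le3L_1^2,\qquad a\le3L_1L_2,\qquad v\le3L_1L_3.
\end{equation}
\end{lemma}

\begin{proof}
Start with a frame of minimum cost, with parameters $a_0,b_0,s_0,v_0$, so that $a_0\le L_1L_2$. We first make the graphs $S_i$ spread at a scale much finer than $K_2$.

Let $R\subseteq X\times Y_i$ be a rectangle of relative size $\beta$. Let $p$, $q$ and $q'$ be the proportions of tuples with $(x,y_i)\in R$ among, respectively, the framed copies, the cliques and the tuples with $(x,y_j)\in S_j$ for all $j$. Suppose that $p>0$ and put $\kappa=1+\eta_1$ and $\bar q=(q+\eta_1q')/\kappa$. Deleting $R$ from $S_i$ does not decrease the cost, so, by the AM--GM inequality,
\[
(1-p)^{\kappa+\eta_2}\le(1-q)(1-q')^{\eta_1}\le(1-\bar q)^\kappa,
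\]
which is also trivially true if $p=1$. Hence, $\bar q\le(1+\eta_2/\kappa)p$. Restricting the box to $R$ does not decrease the cost either, so
\[
(p/\beta)^{\kappa+\eta_2}\beta^{\eta_3}\le(q/\beta)(q'/\beta)^{\eta_1}\le(\bar q/\beta)^\kappa\le e^{\eta_2}(p/\beta)^\kappa.
\]
That is, $p\le e\beta^{1-\eta_3/\eta_2}$. By \eqref{eq:criterion}, the distribution $f_i$ of $(x,y_i)$ in a random framed copy is $(32,K_3)$-spread, where $K_3=L_3/(2L_2)$.

Since $f_i\le2^{a_0}$, there are integers $m_i$ such that a proportion at least $(a_0+1)^{-M}$ of the framed copies have $\lfloor\log^+f_i(x,y_i)\rfloor=m_i$ for all $i$. Call these copies popular. The level set $S_i'=\{(x,y)\in S_i:\lfloor\log^+f_i(x,y)\rfloor=m_i\}$ is $(2^{-s_i'},K_3)$-spread, where $s_i'=\max(0,m_i-5)$. Let $h(x)$ be $|X|$ times the probability that a random framed copy is popular and has apex $x$. Then $h(x)\le2^{m_i+1}|S_i(x)|/|Y_i|$ for each $i$, where $S_i(x)$ is the neighborhood of $x$. Therefore,
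\[
2^{-s_0}=\EE_x\prod_i\frac{|S_i(x)|}{|Y_i|}\ge2^{-\sum_i(m_i+1)}\,\EE h^M\ge2^{-\sum_i(m_i+1)}(a_0+1)^{-M^2},
\]
and so $\sum_is_i'\ge s_0-O(M^2\log n)$.

Replacing each $S_i$ by $S_i'$ increases $a_0$ by $O(M\log n)$ and does not decrease $b_0$. Apply Lemma~\ref{lem:tighten} to the resulting system, which has $M+1$ factors, with $D=L_2^2$, $K=K_2$ and $\cH$ the set of its framed copies. The output is our frame. We take $g_{ij}$ to be the value of $\log(1/\lambda_e)$ for $G_{ij}$, and $s_i$ to be the larger of $s_i'$ and the value of $\log(1/\lambda_e)$ for $S_i'$. This is permissible since $K_3-K_2^2\ge K_2$. We have
\[
(1+\eta)a-s^*-g^*\le(1+\eta)a_0-b_0+O(M^{20}\log n),\qquad s^*\ge s_0-O(M^2\log n),\qquad v\le v_0+K_2^2,
\]
which together give \eqref{eq:frame}. Finally, Lemma~\ref{lem:upper} gives $2^{-a}\le2^{-s^*-g^*}+(M+1)^22^{-K_2}$, while $a\le K_1$ by Lemma~\ref{lem:tighten}. Hence, $a-s^*-g^*\ge-1$, and the other bounds in \eqref{eq:apriori} follow from \eqref{eq:frame}.
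\end{proof}

\subsection{Duplicating the apex}

For $z\in V$ and $\tau\in\{\text{red},\text{blue}\}^I$, let $\cP_{z,\tau}$ be the pattern with sets
\[
\{(x,y,y')\in H_{ij}:(z,y,y')\in H_{ij},\ \chi(z,x,y)=\tau_i,\ \chi(z,x,y')=\tau_j\}.
\]
Thus, the fixed vertex $z$ is a second apex for every copy, and $\tau$ records the colors of the triples containing both apexes.

\begin{lemma}\label{lem:split}
Suppose that $\chi$ has no monochromatic $B_n$ and that $J(\cP)\le L_1$. Let $c$ be a color and let $I_1,\dots,I_n$ be $n$-element subsets of $I$ such that every copy of $\cP$ has $\chi(x,y_i,y_j)=c$ whenever $i\ne j$ lie in the same $I_k$. Then, for any $W\subseteq V$ with $|W|\le n$, there are $z\notin W$ and $\tau$ such that each $I_k$ contains an index $i$ with $\tau_i\ne c$ and
\[
J(\cP_{z,\tau})\le J(\cP)+\Delta.
\]
\end{lemma}

\begin{proof}
Take the frame given by Lemma~\ref{lem:frame} and let $X(\by)$ be the set of $x$ for which $(x,\by)$ is a framed copy. Call $\by$ good if its entries are distinct and $|X(\by)|\ge\sqrt N$. By \eqref{eq:apriori}, there are at least $N^{M+0.9}$ framed copies, so at least half of them have $\by$ good.

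Fix a good $\by$. Label each pair $z,x\in X(\by)$ with the least $k$ such that $\chi(z,x,y_i)=c$ for all $i\in I_k$, or with $0$ if there is no such $k$. By \eqref{eq:ramsey}, all pairs among $n$ random elements of $X(\by)$ have the same label with probability $2^{-O(M\log n)}$. This remains true if we also require the elements to be distinct, to avoid $W$ and to differ from the entries of $\by$. The common label must then be $0$, since label $k\ge1$ would give a $B_n$ of color $c$ with second part $\{y_i:i\in I_k\}$. Hence, a proportion $2^{-O(M\log n)}$ of the pairs $(z,x)\in X(\by)^2$ have label $0$ and $z\notin W$.

By Lemma~\ref{lem:upper}, the tuples $\by$ with $X(\by)\ne\emptyset$ have density at most $2^{1-g^*}$. Here and below, the error term in that lemma is negligible by \eqref{eq:apriori}. The Cauchy--Schwarz inequality and the pigeonhole principle now give a vector $\tau$, not identically $c$ on any $I_k$, such that the triples $(z,x,\by)$ with $z,x\in X(\by)$, $z\notin W$ and $\chi(z,x,y_i)=\tau_i$ for all $i$ have density
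\[
\alpha\ge2^{-2a+g^*-O(M\log n)}
\]
in $X\times X\times\prod_iY_i$.

For $z\in X$, form a new frame by replacing $Y_i$ with $S_i(z)$ and keeping only those edges $(y,y')$ of $G_{ij}$ for which $(z,y,y')\in H_{ij}$. Let $A_z$, $A_z'$, $A_z''$ and $\beta_z$ be, respectively, the numbers of framed copies of $\cP_{z,\tau}$, of cliques, of tuples with all $(x,y_i)\in S_i$ and of all tuples in the new frame, each divided by the size of the old box. Then $\EE_z1_{z\notin W}A_z\ge\alpha$. On the other hand, Lemma~\ref{lem:upper}, applied to the graphs $S_i$, gives
\[
\EE_zA_z'\le2^{1-a-s^*},\qquad\EE_zA_z''\le2^{1-2s^*},\qquad\EE_z\beta_z\le2^{1-s^*}.
\]
There is therefore some $z\notin W$ with
\[
7A_z/\alpha\ge1+2^{a+s^*}A_z'+2^{2s^*}A_z''+2^{s^*}\beta_z.
\]
Write $d=a-s^*-g^*$. Up to additive errors of $O(M\log n)$, the parameters of the frame for this $z$ satisfy
\begin{align*}
a_z-b_z&=\log(A_z'/A_z)\le d, & a_z-s_z&=\log(A_z''/A_z)\le a-s^*+d,\\
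a_z&=\log(\beta_z/A_z)\le a+d, & v_z&\le v+\log(1/A_z)\le v+2a.
\end{align*}
By \eqref{eq:apriori}, $\eta d+2\eta_3a=O(1)$, so the lemma follows from \eqref{eq:frame}.
\end{proof}

\subsection{Duplicating the other vertices}

Let $\pi:I\to I$. A \emph{monochromatic $\pi$-blowup} of $\cP$ is a pattern obtained as follows. If $\pi(i)\ne\pi(j)$, the set for the pair $ij$ is $H_{\pi(i)\pi(j)}$. For each fiber of $\pi$, we choose a color and, for distinct $i$ and $j$ in that fiber, we take the set of all triples $(x,y,y')$ of the chosen color. The next lemma bounds the cost of such a blowup by a quadratic function of $\pi$ which is nearly sharp at the identity.

\begin{lemma}\label{lem:blowup}
If $J(\cP)\le L_1$, then there are real numbers $q_0$, $q_i$ and $q_{ij}=q_{ji}\ge0$, with $q_{ii}=0$, such that the function
\[
q(\pi)=q_0+\sum_iq_{\pi(i)}+\sum_{i<j}q_{\pi(i)\pi(j)}
\]
satisfies $q(\mathrm{id})\le J(\cP)+\Delta$ and, for every $\pi:I\to I$, some monochromatic $\pi$-blowup of $\cP$ has cost at most $q(\pi)$.
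\end{lemma}

\begin{proof}
Take the frame given by Lemma~\ref{lem:frame} and write $\bY=\prod_iY_i$. Set $\theta=\eta_2/(1+\eta)$ and $u=a-(1-\theta)s^*$, so that \eqref{eq:frame} reads
\begin{equation}\label{eq:frame2}
(1+\eta)u-g^*+\eta_3v\le J(\cP)+\Delta/2.
\end{equation}
By \eqref{eq:apriori}, $u+M+2\le D$, where $D=4L_1^2$.

\medskip
\noindent{\bf 1. Choosing a box for each apex.} Each $x\in X$ defines a graph system on $\bY$, with graphs $G_{ij}^x=\{(y,y')\in G_{ij}:(x,y,y')\in H_{ij}\}$. Let $\rho_x(\bT)$ be the density of its cliques in a sub-box $\bT$ and, for a sub-box $\bY'\subseteq\bY$, let
\[
\phi_x(\bY')=\max_{\bT\subseteq\bY'}\rho_x(\bT)\big(|\bT|/|\bY'|\big)^\theta\le1.
\]
For a proportion at least $2^{-a-1}$ of the $x\in X$, the framed copies with apex $x$ have density at least $2^{-a-1}$ in $\bY$. By spreadness, the proportion of $x$ with $|S_i(x)|>2^{1-s_i}|Y_i|$ is at most $2^{s_i-K_2}$. Taking $\bT=\prod_iS_i(x)$, we see that $\phi_x(\bY)\ge2^{-u-M-1}$ for a proportion at least $2^{-a-2}$ of the $x\in X$.

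Now choose a sub-box $X'\times\bY'$ of $X\times\bY$, with relative size $\beta$, so as to maximize
\begin{equation}\label{eq:max}
\beta^{\theta/(2K_1)}\min_{x\in X'}\phi_x(\bY').
\end{equation}
The maximum is at least $2^{-u-M-2}\ge2^{-D}$. Hence, $\beta\ge2^{-K_1^2}$ and $\phi_x(\bY')\ge2^{-u-M-2}$ for all $x\in X'$. In particular, $G_{ij}$ is still $(2^{-g_{ij}},K_1)$-spread on $Y_i'\times Y_j'$.

For each $x\in X'$, fix a box $\bT(x)=\prod_iT_i(x)$ attaining $\phi_x(\bY')$. By its maximality, Lemma~\ref{lem:graphblowup} applies to the system $(G_{ij}^x)$ on $\bT(x)$ and produces integers $c_{ij}$. Let $t_i=\lfloor\log(|Y_i'|/|T_i(x)|)\rfloor\le D/\theta$. Pass to a set $X''\subseteq X'$ with $|X''|\ge n^{-O(M^2)}|X'|$ on which all the $c_{ij}$ and $t_i$ are independent of $x$. The first property in Lemma~\ref{lem:graphblowup} gives
\begin{equation}\label{eq:sum}
\sum_{i<j}c_{ij}+\theta\sum_it_i\le\log(1/\phi_x(\bY'))+M^2\le u+O(M^2).
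\end{equation}

\medskip
\noindent{\bf 2. The chosen boxes are spread.} We claim that $S_i'=\{(x,y):x\in X'',\ y\in T_i(x)\}$ is $(2^{3-t_i},K_1)$-spread on $X''\times Y_i'$. Suppose that a vertex of $T_i(x)$ lies in a proportion $p$ of the cliques in $\bT(x)$. Comparing $\bT(x)$ with the box obtained by deleting this vertex gives $1-p\le(1-1/|T_i(x)|)^{1-\theta}$, so $p\ge(1-\theta)/|T_i(x)|$. Thus, shrinking $T_i(x)$ to any nonempty subset multiplies the clique density by at least $1-\theta$.

Given a nonempty $U\subseteq Y_i'$, let $X_U$ be the set of $x\in X''$ with $|T_i(x)\cap U|>2^{3-t_i}|U|$. If $x\in X_U$, then replacing $Y_i'$ by $U$ and $T_i(x)$ by $T_i(x)\cap U$ shows that $\phi_x$ increases by a factor of at least $(1-\theta)8^\theta\ge2^\theta$. By the maximality of \eqref{eq:max},
\[
|X_U||U|\le2^{-2K_1}|X'||Y_i'|\le2^{-K_1}|X''||Y_i'|.
\]
Since any $U'\subseteq X''$ sends at most $2^{3-t_i}|U'||U|+|X_U||U|$ edges of $S_i'$ to $U$, the claim follows.

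The triangles formed by $S_i'$, $S_j'$ and $G_{ij}$ have density at least $2^{-c_{ij}-t_i-t_j-2}$ in $X''\times Y_i'\times Y_j'$, by the second property in Lemma~\ref{lem:graphblowup}. Comparing this with the upper bound from Lemma~\ref{lem:upper}, whose error term is negligible since $c_{ij}+t_i+t_j\le L_2^2$, we get
\begin{equation}\label{eq:cg}
g_{ij}\le c_{ij}+9.
\end{equation}

\medskip
\noindent{\bf 3. A frame for the blowup.} Given $\pi$, consider the frame on $X''\times\prod_iY_{\pi(i)}'$ consisting of the graphs $S_{\pi(i)}'$ and the $\pi$-blowup of the system $(G_{ij})$ on $\bY'$. With $g_{ii}=0$, write
\[
c(\pi)=\sum_{i<j}c_{\pi(i)\pi(j)},\qquad g(\pi)=\sum_{i<j}g_{\pi(i)\pi(j)},\qquad t(\pi)=\sum_it_{\pi(i)}.
\]
First ignore the conditions on pairs inside a fiber. By the third property in Lemma~\ref{lem:graphblowup}, applied for each $x\in X''$, the framed copies then have density at least $2^{-c(\pi)-t(\pi)-O(M^2)}$. In a uniformly random framed copy, conditional on the apex and all entries outside a given fiber, the entries in that fiber are independent and uniform on a common set. If the fiber has order $k$, then \eqref{eq:ramsey} allows us to impose one of the two colors on it while keeping a proportion at least $2^{-2k^2-1}$ of the copies. This does not affect the conditional independence in any other fiber, so we can treat the fibers one after another. We obtain a monochromatic $\pi$-blowup for which the frame has
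\[
a_\pi\le c(\pi)+t(\pi)+O(M^2)\le L_2^2.
\]
Clearly, $s_\pi\ge t(\pi)$. Moreover, Lemma~\ref{lem:upper} gives $b_\pi\ge t(\pi)+g(\pi)-3M-1$, its error term being less than $2^{-a_\pi-1}\le2^{-b_\pi-1}$. The cost of the frame is therefore at most
\[
(1+\eta)c(\pi)+\eta_2t(\pi)-g(\pi)+\eta_3v_\pi+O(M^2).
\]
This is at most $q(\pi)$ if we take
\[
q_0=\eta_3\log\frac{N}{|X''|}+\frac\Delta4,\qquad q_i=\eta_2t_i+\eta_3\log\frac N{|Y_i'|},\qquad q_{ij}=(1+\eta)c_{ij}-g_{ij}+9\quad(i\ne j).
\]
By \eqref{eq:cg}, $q_{ij}\ge0$. Finally, $v_{\mathrm{id}}\le v+2K_1^2$, so \eqref{eq:sum} and \eqref{eq:frame2} give
\[
q(\mathrm{id})\le(1+\eta)u-g^*+\eta_3v+\Delta/4+O(M^2)\le J(\cP)+\Delta.\qedhere
\]
\end{proof}

We will exploit the fact that $q$ is quadratic through the following observation.

\begin{lemma}\label{lem:quadratic}
Let $I_1,\dots,I_n$ be sets of order $n\ge2$. If $h:I_1\times\dots\times I_n\to[0,\infty)$ is a sum of real functions that each depend on at most two coordinates, then $\max h\le n^4\,\EE h$.
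\end{lemma}

\begin{proof}
We have
\[
h(\omega)=\sum_{k<l}\EE[h\mid\omega_k,\omega_l]-(n-2)\sum_k\EE[h\mid\omega_k]+\binom{n-1}2\EE h,
\]
as one checks separately for constants, for mean-zero functions of one coordinate and for functions of two coordinates with mean zero in each. Since $h\ge0$, each term in the first sum is at most $n^2\,\EE h$ and each term in the second sum is nonnegative.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Partition $I=[n]^3$ into $n$ \emph{groups} according to the first coordinate, and partition each group into $n$ \emph{cells} of order $n$ according to the second coordinate.

\begin{definition}
A tuple $(x,\by)\in V\times V^I$ is a \emph{red cone} if, for all distinct $i,j\in I$, the color $\chi(x,y_i,y_j)$ is red when $i$ and $j$ are in different groups and blue when they are in the same group. A \emph{blue cone} is defined in the same way with the colors exchanged.
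\end{definition}

We treat colorings with many cones in Section~\ref{sec:many} and colorings with few cones in Section~\ref{sec:few}.

\subsection{Colorings with many cones}\label{sec:many}

\begin{prop}\label{prop:many}
If there are at least $2^{-n^{10}}N^{M+1}$ red cones, then $\chi$ contains a monochromatic $B_n$.
\end{prop}

\begin{proof}
Suppose that there is no monochromatic $B_n$. We keep track of one partial red copy of $B_n$, which runs across the groups, and $n$ partial blue copies, one for each group. Given a tuple $(x,\by)$, say that $W\subseteq V$ is \emph{attached in color $c$} to a family of cells if, for all $z\in W$, $z'\in W\setminus\{z\}$ and all $i$ and $j$ in different cells of the family, each of the triples
\[
(z,y_i,y_j),\qquad(z,x,y_i),\qquad(z,z',y_i)
\]
has color $c$. The first two conditions are imposed even if $|W|=1$.

A \emph{position} consists of a red/blue coloring of the cells together with sets $W_0,W_1,\dots,W_n\subseteq V$ of order at most $n$, where $W_0=\emptyset$ unless every group has a blue cell. If every group has a blue cell, we call the first blue cell in each group a \emph{leading} cell. A position imposes the following conditions on a tuple $(x,\by)$.
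\begin{enumerate}
\item For $i\ne j$, the triple $(x,y_i,y_j)$ is red if $i$ and $j$ are in different groups, is blue if they are in different cells of the same group and has the color of their cell if they are in the same cell.
\item For $1\le g\le n$, the set $W_g$ is attached in blue to the cells of the $g$th group.
\item If $W_0\ne\emptyset$, then it is attached in red to the leading cells.
\end{enumerate}
These conditions define a pattern, in which $H_{ij}$ encodes all those that mention no index other than $i$ and $j$. The \emph{cost} of the position is the cost of this pattern and its \emph{score} is
\[
n^{74}\sum_{g=1}^n|W_g|+n^{68}\cdot\#\{\text{red cells}\}+n^{66}|W_0|\le2n^{76}.
\]

Choose a position for which cost minus score is as small as possible. Let $\cP$ be its pattern and $J=J(\cP)$. If all cells are blue and all the sets are empty, then the copies are exactly the red cones, so the complete graph system on $V\times V^I$ shows that this position has cost at most $3n^{10}$. Hence, $J\le3n^{10}+2n^{76}\le L_1-\Delta$. In particular, $\cP$ has a copy whose entries are distinct and avoid all the $W_g$. If some $W_g$ had order $n$, then $W_g$, together with one $y_i$ from each of the $n$ cells to which it is attached, would span a monochromatic $B_n$. Thus, $|W_g|<n$ for $0\le g\le n$.

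We now select $n$ \emph{active} cells $I_1,\dots,I_n$, all of the same color $c$, and one of the sets $W$.
\begin{itemize}
\item If every group has a blue cell, the active cells are the leading cells, $c$ is blue and $W=W_0$.
\item Otherwise, all cells in some group $g$ are red. These are the active cells, $c$ is red and $W=W_g$.
\end{itemize}
Let $\bar c$ be the other color. In both cases, $W$ is attached to the active cells in color $\bar c$ and every copy of $\cP$ has $\chi(x,y_i,y_j)=\bar c$ for $i$ and $j$ in different active cells.

By Lemma~\ref{lem:split}, there are $z\notin W$, $\tau$ and $\omega^*\in I_1\times\dots\times I_n$ such that $J(\cP_{z,\tau})\le J+\Delta$ and $\tau_{\omega_k^*}=\bar c$ for all $k$. Let $q$ be the function given by Lemma~\ref{lem:blowup} for $\cP_{z,\tau}$. For $\omega\in I_1\times\dots\times I_n$, let $\pi_\omega$ send every element of $I_k$ to $\omega_k$ and fix all indices outside the active cells. Then $q(\pi_\omega)$ is a sum of functions that each depend on at most two coordinates of $\omega$. If we average over $\omega$, we recover every term of $q(\mathrm{id})$ except for the nonnegative terms $q_{ij}$ with $i$ and $j$ in the same active cell. Therefore,
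\begin{equation}\label{eq:mean}
\EE_\omega\, q(\pi_\omega)\le q(\mathrm{id})\le J+2\Delta.
\end{equation}

For each $\omega$, fix a monochromatic $\pi_\omega$-blowup $\cP_\omega$ of $\cP_{z,\tau}$ with cost at most $q(\pi_\omega)$. Its choice of colors for the fibers recolors the active cells. The conditions above depend on an index only through its cell, and $\pi_\omega$ preserves cells. Hence, every copy $(x,\by)$ of $\cP_\omega$ satisfies the first condition for the new coloring of the cells, and each $W_g$, for $0\le g\le n$, is still attached to the same cells as before.

If $\omega=\omega^*$, then even $W\cup\{z\}$ is attached to the active cells in color $\bar c$. Indeed, let $i$ and $j$ lie in different active cells. Then $\chi(z,x,y_i)=\bar c$ by the choice of $\omega^*$. Moreover, $(z,y_i,y_j)$ satisfies all the conditions that $\cP$ imposes on $(x,y_i,y_j)$, so $\chi(z,y_i,y_j)=\bar c$ and $\chi(z',z,y_i)=\bar c$ for all $z'\in W$.

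We now compare these patterns with our minimal position.

\medskip
\noindent\emph{Case 1: $c$ is blue.} If $\cP_\omega$ turns some active cell red, then we use the new coloring and replace $W_0$ by the empty set. This gives a position with cost at most $q(\pi_\omega)$ whose score is larger by at least $n^{68}-n^{67}$, so $q(\pi_\omega)\ge J+n^{66}$. If all active cells stay blue, then every copy of $\cP_\omega$ is a copy of $\cP$, so $q(\pi_\omega)\ge J$. If this happens for $\omega=\omega^*$, we may add $z$ to $W_0$ and again deduce that $q(\pi_{\omega^*})\ge J+n^{66}$. Thus, $h(\omega)=q(\pi_\omega)-J$ is nonnegative and $h(\omega^*)\ge n^{66}$. But $\EE h\le2n^{61}$ by \eqref{eq:mean}, contradicting Lemma~\ref{lem:quadratic}.

\medskip
\noindent\emph{Case 2: $c$ is red.} Here $W_0=\emptyset$, so each recoloring gives a position with cost at most $q(\pi_\omega)$. Its score is smaller by at most $n^{69}$, since at most $n$ red cells are lost. For $\omega=\omega^*$, we may also add $z$ to $W_g$, which gains $n^{74}$. Thus, $h(\omega)=q(\pi_\omega)-J+n^{69}$ is nonnegative and $h(\omega^*)\ge n^{74}$. But $\EE h\le n^{69}+2n^{61}$, again contradicting Lemma~\ref{lem:quadratic}.
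\end{proof}

\subsection{Colorings with few cones}\label{sec:few}

We use the following theorem of Fox and Sudakov~\cite{FS}. There is an absolute constant $C_2$ such that, for every $0<\eps<1/2$ and every graph $H$ on $k\ge2$ vertices, any $m$-vertex graph with no induced copy of $H$ has an induced subgraph on at least $2^{-C_2k\log^2(1/\eps)}m$ vertices with edge density at most $\eps$ or at least $1-\eps$.

For a bounded clique size and an unspecified constant of proportionality, statements like the next lemma follow from a theorem of Chudnovsky and Seymour~\cite{CS}.

\begin{lemma}\label{lem:link}
Suppose that a red/blue coloring of $K_m$ does not contain $n$ disjoint cliques of order $n^2$ in one color with all edges between them in the other color. Then, for one of the two colors, there is a set of at least $2^{-n^4}m$ vertices containing no $K_{n^2}$ of that color.
\end{lemma}

\begin{proof}
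Apply the theorem of Fox and Sudakov to the red graph, with $k=n^3$ and $\eps=1/(8n^5)$. We obtain a set $U$ with $|U|\ge2^{-O(n^3\log^2n)}m$ in which one color, say blue, has density at most $\eps$. If $|U|<4n^3$, a single vertex suffices. Otherwise, take a maximal family of disjoint blue copies of $K_{n^2}$ in $U$. If they cover at most half of $U$, the uncovered vertices form the required set.

Suppose instead that there are $\ell\ge|U|/(2n^2)\ge2n$ of these cliques. At most $\eps|U|^2/2\le\ell^2/(4n)$ pairs of them are joined by a blue edge. By Tur\'an's theorem, there are at least $\ell/(1+\ell/(2n))\ge n$ cliques with only red edges between them, a contradiction.
\end{proof}

\begin{prop}\label{prop:few}
If there are fewer than $2^{-n^{10}}N^{M+1}$ cones of each color, then $\chi$ contains a monochromatic $K_{2n}^{(3)}$.
\end{prop}

\begin{proof}
The expected number of cones with distinct entries in a random set of $2^{n^6}$ vertices is at most $2\cdot2^{-n^{10}}2^{n^6(M+1)}<1$. Fix a set $U_0$ of this order which contains no such cone. Then, for each $x\in U_0$, the coloring $\chi(x,\cdot,\cdot)$ satisfies the hypothesis of Lemma~\ref{lem:link} on every subset of $U_0\setminus\{x\}$.

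We construct vertices $v_1,\dots,v_{4n}$, colors $c_1,\dots,c_{4n}$ and sets $U_0\supseteq U_1\supseteq\dots\supseteq U_{4n}$ such that:
\begin{enumerate}
\item $v_i\in U_{i-1}\setminus U_i$ and $|U_i|\ge2^{-2n^4}|U_{i-1}|$;
\item $\chi(v_j,v_i,u)=c_j$ for all $j<i$ and $u\in U_i$;
\item every $n^2$ vertices of $U_i$ include a pair $u,u'$ with $\chi(v_i,u,u')=c_i$.
\end{enumerate}
Suppose that $0\le i<4n$ steps have been completed, so that $|U_i|\ge2^{n^6-8n^5}$. Call a pair $u,u'\in U_i$ good if $\chi(v_j,u,u')=c_j$ for all $j\le i$, and label every other pair with an index $j$ for which this fails. By the third property, no $K_{n^2}$ has all its pairs labelled with the same index. Hence, by Ramsey's theorem, every set of $R=(4n)^{4n^3}$ vertices in $U_i$ contains a good pair. Some vertex $v_{i+1}\in U_i$ therefore forms a good pair with at least $|U_i|/R-1\ge2^{-n^4}|U_i|$ others. Applying Lemma~\ref{lem:link} to the coloring $\chi(v_{i+1},\cdot,\cdot)$ on these vertices gives $U_{i+1}$ and $c_{i+1}$.

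Finally, at least $2n$ of the colors $c_j$ are equal and, by the second property, the corresponding vertices $v_j$ form a monochromatic clique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry, Proposition~\ref{prop:many} also holds for blue cones. Since $B_n\subseteq K_{2n}^{(3)}$, Propositions~\ref{prop:many} and~\ref{prop:few} show that $r(B_n)\le N=2^{n^{O(1)}}$ for all sufficiently large $n$. The finitely many remaining values of $n\ge2$ are covered by increasing the constant.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\subsection{The exponent}

We now know that $\log\log r(B_n)=\Theta(\log n)$, but Erd\H{o}s's question in its sharp form, whether $r(B_n)=2^{O(n^2)}$, remains open. Our proof passes through several scales, each a large power of the last, and we do not expect that optimizing it would bring the exponent close to $2$.

\subsection{More colors}

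For completeness, we check that the Erd\H{o}s--Hajnal stepping-up coloring rules out an analogue of Theorem~\ref{thm:main} for four colors.

\begin{prop}
For $n\ge3$, $r(B_n;4)>2^{r(K_n)-1}$.
\end{prop}

\begin{proof}
Let $m=r(K_n)-1$ and let $\varphi$ be a two-coloring of the pairs of $\{0,\dots,m-1\}$ with no monochromatic $K_n$. For distinct $u,v\in\{0,\dots,2^m-1\}$, let $\delta(u,v)$ be the most significant binary digit in which they differ. If $u<v<w$, then $\delta(u,v)$ and $\delta(v,w)$ are distinct and the larger of them equals $\delta(u,w)$. Color $uvw$ by recording which of the two is larger, together with $\varphi(\delta(u,v),\delta(v,w))$.

Suppose that there is a monochromatic $B_n$ in which the first is always larger. Let $w$ be its largest vertex and let $u_1<\dots<u_n$ be the part not containing $w$. For $i<j$, we have $\delta(u_i,w)=\delta(u_i,u_j)>\delta(u_j,w)$, so the numbers $\delta(u_i,w)$ form a monochromatic $K_n$ under $\varphi$, a contradiction. If the second is always larger, we argue in the same way with the smallest vertex.
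\end{proof}

This leaves the case of three colors. Our proof uses the fact that a triple which avoids one color must have the other, so a new idea would be needed here.

\begin{conj}
There is an absolute constant $C$ such that $r(B_n;3)\le2^{n^C}$ for all $n\ge2$.
\end{conj}

\subsection{More parts}

Every constraint on three variable vertices in our patterns involves the apex. This is what allows Lemma~\ref{lem:blowup} to be deduced from a counting lemma for graphs. To treat three or more parts in a similar way, one would have to duplicate vertices while preserving constraints on triples that avoid the apex. We nevertheless expect the conclusion to persist.

\begin{conj}
For every $k$, there is a constant $C_k$ such that every $k$-colorable $3$-graph $H$ on $n\ge2$ vertices satisfies $r(H)\le2^{n^{C_k}}$.
\end{conj}

\end{document}
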